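# Species with different speeds cannot coexist in planar first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Häggström and Pemantle conjectured in 1998 that two infections with different rates, competing for the sites of $\mathbb Z^d$, cannot both grow forever. They later proved this for all ratios of the rates outside an unidentified countable set. We prove the conjecture in the plane, for every ratio, and for all absolutely continuous passage times with an exponential moment. Nothing is assumed about the limit shape or about the existence of scaling exponents. In higher dimensions we prove the conjecture when the curvature exponent of the limit shape is uniformly larger than one.

## 1. Introduction

Place i.i.d. positive weights $(w_e)$ with law $\mu$ on the nearest-neighbor edges of $\mathbb Z^d$, $d\ge2$. The weight of a path is the sum of the weights of its edges. The passage time $T(x,y)$ is the least weight of a path from $x$ to $y$, and a minimizing path is a *geodesic*. Functions on $\mathbb Z^d$ are extended to $\mathbb R^d$ by rounding. Throughout, $\mu$ is absolutely continuous and $\mathbb Ee^{cw_e}<\infty$ for some $c>0$. Then $g(x)=\lim_n T(0,nx)/n$ is a norm, and its unit ball is the *limit shape*.

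The finer geometry of this model is expected to be governed by a fluctuation exponent $\chi$ and a transversal exponent $\xi$. Chatterjee [4] and Auffinger and Damron [3] proved that $\chi=2\xi-1$, assuming that the exponents exist in a strong sense. With $\xi<1$ the relation gives $\chi<\xi$, which says that the boundary of a growing ball is nearly flat on intermediate scales. The shape theorem sees only the largest scale and gives no such information. One of the best known problems that turns on this flatness concerns competition.

Fix $\alpha\in(0,1)$ and disjoint finite nonempty sets $A_1,A_2\subset\mathbb Z^d$. At time $0$ the sites of $A_1$ are infected by the *weak* type and those of $A_2$ by the *strong* type. From a site that it has infected, the weak type crosses an edge $e$ in time $w_e$, and the strong type in time $\alpha w_e$. A site belongs forever to the first type that reaches it. Almost surely there are no ties. For exponential weights this is the *two-type Richardson model* with rates $1$ and $1/\alpha$. The types *coexist* if each infects infinitely many sites.

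Häggström and Pemantle [11] conjectured that in the Richardson model coexistence is possible exactly when the rates are equal. The main goal of this paper is to prove this on $\mathbb Z^2$. We do not prove that $\chi$ and $\xi$ exist. We replace them by unconditional estimates that are just strong enough.

We end this section with earlier work. Coexistence at equal rates was proved in [11] for $d=2$, and by Garet and Marchand [9] and Hoffman [13] for all $d$. Häggström and Pemantle [12] excluded coexistence for all but countably many $\alpha$. Their argument uses monotonicity in $\alpha$ and does not identify any particular value. Deijfen and Häggström [7] showed that on other graphs coexistence can occur at isolated ratios, so the geometry of the lattice has to be used. Garet and Marchand [10] proved that the two types cannot both have positive density, and Ahlberg, Deijfen and Hoffman [1] proved the conjecture on the half-plane.

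Lemma 4.3(b) below is close to arguments in [10, 12]. The perturbation in Section 4.4 is an adaptive version of a method for fluctuation lower bounds used by Chatterjee [5] and by Dembin, Elboim and Peled [8]. Its arithmetic is that of the Newman–Piza inequality $\chi\ge(1-\xi)/2$ [15].

### 1.1. Outline of the paper

Section 2 states the main result and sketches its proof. Section 3 discusses higher dimensions. Sections 4 and 5 contain the proofs.

## 2. Results

**Theorem 2.1.** *Let $d=2$, and let $A_1$ and $A_2$ each be connected. For every $\alpha\in(0,1)$, almost surely one of the two types infects only finitely many sites.*

In the Richardson model, the possibility of coexistence does not depend on the finite initial sets, provided that neither encloses the other [6]. Together with [11], Theorem 2.1 therefore gives the following.

**Theorem 2.2.** *Consider the two-type Richardson model on $\mathbb Z^2$, started from finite sets neither of which encloses the other. Coexistence has positive probability if and only if the two rates are equal.*

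**Remark.** It follows that the survival probability of each type in Theorem 2.1 is continuous in $\alpha\in(0,1)$. Indeed, the extinction of a type is decided by finitely many strict inequalities. Both extinction probabilities are therefore lower semicontinuous, and by the theorem they add up to one.

### 2.1. Sketch of the proof

Let $\tau(x)$ be the time at which $x$ is infected, and let $T(x)=\min_{a\in A_1\cup A_2}T(a,x)$. Call $\ell(x)=T(x)-\tau(x)$ the *lead* at $x$. Weak sites have lead zero. If the strong type has some lead at a place where $T$ increases at nearly unit rate along a ray, it can run along the ray, enlarge its lead and surround the weak type. So coexistence requires the strong type to stay inside sharp valleys of the front.

Consider the process around time $t$. The shape theorem with error $t^{1/2}$ rules out valleys above scale $t^{1/2}$. We apply it a second time, to the last stretches of geodesics, of length slightly more than $t^{1/2}$. This rules out valleys above scale $t^{1/4}$, at least along a positive fraction of any infinite infection path. Edges of the limit shape with a corner at each end need a separate argument here, and we give one.

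It remains to produce a lead larger than $t^{1/4}$. If the lead stays below $h$, planarity confines the strong part of the front to a region of diameter $O(h)$. This region sweeps out $O(th)$ edges. We can speed up all of them by $\varepsilon\ll(th)^{-1/2}$ without noticeably changing the law of the process, and this adds a lead of order $\varepsilon t$. The added lead exceeds $h$ when $h\ll t^{1/3}$. Since $1/4<1/3$, the choice $h=t^{0.3}$ gives a contradiction.

## 3. Extensions

For $d\ge3$ the strong type need not be confined to a thin tube, and we do not settle the conjecture unconditionally. We reduce it to the following condition on the limit shape: there are $\kappa>1$ and $C$ such that

$$g(x+z)+g(x-z)-2g(x)\le C\,g(z)^\kappa\qquad\text{whenever } g(x)=1.\tag{3.1}$$

This is a uniform version of the upper bound in the definition of the curvature exponent in [3, Section 3]. It is expected to hold with $\kappa=2$. No lower bound on the curvature is needed.

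**Theorem 3.1.** *Let $d\ge2$, let the weights be exponential, and assume (3.1). For every $\alpha\in(0,1)$ and all finite $A_1,A_2$, coexistence has probability zero.*

**Remark.** A recent preprint [16] shows that the planar exponential limit shape is strictly convex and has a $C^1$ boundary. We do not use this. For that law it would remove the exceptional faces from Proposition 4.4, but the rest of Section 4 would still be needed.

## 4. Proof of Theorem 2.1

Write $\|x\|=g(x)$. Distances, balls $B(x,r)$ and unit vectors refer to this norm. Put
$$\beta=\frac{1+\alpha}2,\qquad \gamma=\beta-\alpha=1-\beta .$$
The constants $c,C$ may depend on $\mu,\alpha,A_1,A_2$. The parameter $t$ is large, and $o(1)$ refers to $t\to\infty$.

### 4.1. Preliminary lemmas

This subsection holds in every dimension. We use two results, valid for $x\in\mathbb Z^d$ with $|x|\ge2$:

$$\mathbb P\big(|T(0,x)-\mathbb ET(0,x)|\ge\lambda|x|^{1/2}\big)\le Ce^{-c\lambda},\qquad 0\le \mathbb ET(0,x)-\|x\|\le C|x|^{1/2}\log|x|.\tag{4.1}$$

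The first is due to Kesten [14] for $\lambda\le c|x|$; for larger $\lambda$ it follows by comparison with a fixed path. The second is due to Alexander [2]. A union bound gives the next lemma.

**Lemma 4.1.** *There are events $\Omega_t$, increasing in $t$ and with $\mathbb P(\Omega_t)\to1$, on which the following holds. For all $x,y$, with $u=\max(t,\|x\|,\|y\|)$,*
$$\big|T(x,y)-\|x-y\|\big|\le u^{0.005}(1+\|x-y\|)^{1/2},$$
*and the edges at $x$ have weight at most $u^{0.005}$.*

In particular, on $\Omega_t$, for points of norm $O(t)$,

$$\big|T(x)-\|x\|\big|\le t^{0.51},\qquad \tfrac12\|x-y\|-t^{0.02}\le T(x,y)\le 2\|x-y\|+t^{0.02}.\tag{4.2}$$

A *boosted process* is a competition process in which we lower the weights of some edges whose first infected endpoint is strong. The original process is a special case. The symbols $w_e$ and $T$ always refer to the original weights, and the lead is $\ell=T-\tau$.

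**Lemma 4.2.** *In any boosted process:*

*(a) $|\tau(x)-\tau(y)|\le T(x,y)$ and $\ell\ge0$. Every site with positive lead is strong.*

*(b) Let $x_0$ be strong, let $x_0,\dots,x_k$ be a path, and let $W_j$ be the weight of its first $j$ edges. Suppose that $\tau(x_0)+\alpha W_j<T(x_j)$ for $1\le j\le k$. Then each $x_j$ is strong and $\tau(x_j)\le\tau(x_0)+\alpha W_j$.*

*(c) If a geodesic realizing $T(z)$ contains a strong site $q$, then $\ell(z)\ge(1-\alpha)(T(z)-T(q))$.*

*In the original process, almost surely every strong site outside $A_2$ has positive lead.*

*Proof.* Either type crosses $e$ in time at most $w_e$. This gives the first two claims of (a). A weak site is infected along a path of weak sites, whose edges keep their original weights. So $\tau\ge T$ at weak sites, which proves the third claim. Part (b) follows by induction on $j$, and (c) is a special case of (b).

Finally, suppose that $x\notin A_1\cup A_2$ has lead zero in the original process. By (c), all earlier sites on its geodesic are weak. The weak type therefore reaches $x$ at time $T(x)=\tau(x)$, and since there are no ties, $x$ is weak. ∎

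**Lemma 4.3.** *On $\Omega_t$, the following holds in any boosted process.*

*(a) Let $u=\max(t,\|x\|)$, $m\ge u^{0.2}$ and $0\le D\le u$, and let $v$ be a unit vector. Suppose that $\ell(x)\ge2m$ and*
$$T(x+rv)\ge T(x)+\beta r-m\qquad(0\le r\le D).$$
*Then $\ell(x+Dv)\ge\gamma D/2$.*

*(b) If $\ell(x)\ge\|x\|^{0.52}$ for some $x$ with $\|x\|\ge t/2$, then the weak type is finite.*

*Proof.* (a) Cut the segment from $x$ to $x+Dv$ at points $x+r_jv$ spaced by $u^{0.1}$, and join consecutive points by geodesics. A site $q$ on the piece starting at $x+r_jv$ is reached with weight $W\le(1+o(1))r_j+Cu^{0.1}$. It also satisfies $T(q)\ge T(x+r_jv)-Cu^{0.1}$. Hence
$$T(q)-\tau(x)-\alpha W\ge m+(\gamma-o(1))r_j-Cu^{0.1}>0,$$
and Lemma 4.2(b) gives the claim.

(b) Apply (a) with $v=x/\|x\|$, $m=u^{0.51}$ and $D=\|x\|$. We get $\ell(2x)\ge\gamma\|x\|/2$. Since $|\ell(y)-\ell(y')|\le2T(y,y')$, every $y\in B(2x,c\|x\|)$ again satisfies the hypothesis of (b).

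Now iterate. Each step doubles the point and allows a fixed relative change in both its direction and its norm. So every point of large enough norm is reached. All such points have positive lead and are strong. ∎

### 4.2. Flat points along a path

From here to the end of Section 4, $d=2$. We use the scales
$$h=t^{0.30},\qquad R=t^{0.54},\qquad L=t^{0.56},\qquad S=t^{0.58}.$$
Let $M$ be a constant, to be fixed in Lemma 4.5. Call $x$ *flat* if there is a unit vector $v$ such that

$$T(z+rv)\ge T(z)+\beta r-h\qquad\text{for all } z\in B(x,Mh),\ 0\le r\le R.\tag{4.3}$$

Apply Lemma 4.3(a) with $m=h$ and $D=R$, and then Lemma 4.3(b). This shows that on $\Omega_t$, in any boosted process,

$$\text{if the weak type is infinite and } x \text{ is flat with } 0.9t\le\|x\|\le4t,\text{ then } \ell<2h\text{ on }B(x,Mh).\tag{4.4}$$

**Proposition 4.4.** *Let $C_0$ be a constant. On $\Omega_t$, let $\pi:[t,3t]\to\mathbb R^2$ be a continuous curve with*
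$$\big|\|\pi(s)\|-s\big|\le t^{0.53},\qquad \|\pi(s)-\pi(s')\|\le C_0|s-s'|+t^{0.03}.\tag{4.5}$$
*Then every interval $I\subset[t,3t]$ of length $L$ contains at least $cL/h$ times $s$, at mutual distance at least $h$, for which $\pi(s)$ is flat.*

*Proof.* For $x\neq0$, let $\partial g(x)$ be the set of linear functionals $\rho\le g$ with $\rho(x)=g(x)$. For such a functional $\rho$, the face $F_\rho=\{v:\|v\|=\rho(v)=1\}$ is a point or a segment. Call this face *exceptional* if for every $v\in F_\rho$ there are $v'\in F_\rho$ and $\rho'\in\partial g(v')$ with $\rho'(v)\le\beta$.

Since $\rho'(v)\ge1-\|v-v'\|$, an exceptional face has length at least $\gamma$. So there are finitely many of them. If $v$ is an endpoint of such a face, then $v'$ must be the other endpoint and $\rho'\ne\rho$. Thus both endpoints are corners of the limit shape.

*Step 1: sources.* Fix a point $x_0\in\pi(I)$. All points $x,z$ below are within distance $O(L)$ of $x_0$. Let $Y$ be the set of sites $y$ with $S\le\|x_0-y\|\le S+C$, and put $E=t^{0.297}$. The geodesic realizing $T(z)$ contains a site $y(z)\in Y$. By Lemma 4.1,

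$$T(z)\le T(y)+\|z-y\|+E\quad(y\in Y),\qquad T(z)\ge T(y(z))+\|z-y(z)\|-E.\tag{4.6}$$

Let $y=y(z+rv)$. By (4.6) and convexity,

$$T(z+rv)-T(z)\ge r\rho'(v)-2E\qquad\text{for }\rho'\in\partial g(z-y).\tag{4.7}$$

Also, for $y=y(z)$ and any $\rho\in\partial g(x)$, (4.2) and (4.6) give

$$\rho(x-y)\ge\|x\|-\|y\|\ge\|x-y\|-O(L)=(1-o(1))\|x-y\|.\tag{4.8}$$

*Step 2: points that are not flat.* We claim the following, uniformly as $t\to\infty$. If $x\in\pi(I)$ is not flat, then $x$ lies in the cone over an exceptional face $F$. Moreover, for each endpoint $v$ of $F$, with $v'$ the other endpoint, there are $z\in B(x,Mh)$ and $r\le R$ such that

$$T(z+rv)<T(z)+\beta r-h,\qquad \frac{x_0-y(z+rv)}{S}=v'+o(1).\tag{4.9}$$

It suffices to prove this along a subsequence of any sequence of non-flat points $x_n$ with $t_n\to\infty$. We may assume that there are $\rho_n\in\partial g(x_n)$ converging to some $\rho$.

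Fix $v\in F_\rho$, and choose $z_n,r_n$ violating (4.3). Put $y_n=y(z_n+r_nv)$. Since $2E<h$, (4.7) gives $\rho_n'(v)<\beta$ for $\rho'_n\in\partial g(z_n-y_n)$. By (4.8), along a subsequence $(z_n-y_n)/S$ converges to some $v'\in F_\rho$. Along a further subsequence $\rho_n'$ converges to some $\rho'\in\partial g(v')$, and $\rho'(v)\le\beta$.

So $F_\rho$ is exceptional, and (4.9) holds for its endpoints. These endpoints are corners. Supporting functionals at directions outside $F_\rho$ therefore stay away from $\rho$. Hence $x_n$ lies in the cone over $F_\rho$ for large $n$, and the claim follows.

*Step 3: a coordinate that increases.* Choose finitely many unit vectors that include the endpoints of all exceptional faces, include no interior point of these faces, and cut the plane into sectors of angle less than $180^\circ$. Write each $z$ as $\sum_v\Psi_v(z)v$, using only the two vectors that bound its sector. The functions $\Psi_v$ are nonnegative and Lipschitz. On the cones over exceptional faces, $\sum_v\Psi_v(z)=\|z\|$.

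If the non-flat times in $I$ lie in an interval of length $L/2$, we are done. Otherwise take two non-flat times $s_-,s_+$ with $s_+-s_->L/2$. By (4.5) and Step 2, there is $v$ such that
$$\Psi_v(\pi(s_+))-\Psi_v(\pi(s_-))\ge c_1L.$$
For each level $a$ strictly between these two values, let $s(a)$ be the first time after $s_-$ at which $\Psi_v(\pi(s))=a$. The function $s(a)$ is increasing.

If $\pi(s(a))$ is not flat, then its face in Step 2 has $v$ as an endpoint, because $a>0$. There are at most two such faces. Fix one, $F=F_\rho$, with endpoints $v$ and $v'$. Let $\mathcal A$ be the set of levels that correspond to it. We will show that its outer Lebesgue measure satisfies

$$|\mathcal A|=o(L).\tag{4.10}$$

Given (4.10), we can choose $cL/h$ levels, at mutual distance at least $Ch$, for which $\pi(s(a))$ is flat. By (4.5), their times are at mutual distance at least $h$ if $C$ is large. This proves the proposition.

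*Step 4: proof of (4.10).* For $a\in\mathcal A$, take $z_a,r_a$ as in (4.9), and let $y_a=y(z_a+r_av)$. By (4.2), $r_a\ge h/4$. Define
$$\phi(z)=\min_{a\in\mathcal A}\big[T(y_a)+\|z-y_a\|\big]-\rho(z).$$

Since $\rho(v)=1$, the function $\phi$ is nonincreasing in the direction $v$. Every vector $z-y_a$ has direction $v'+o(1)$, and $\rho(v')=1$. So $\phi$ has Lipschitz constant $o(1)$ in the direction $v'$.

By (4.6), $\phi\ge T-\rho-E$ everywhere, and $\phi\le T-\rho+E$ at the points $z_a+r_av$. Therefore (4.9) gives

$$\phi(z_a)-\phi(z_a+r_av)\ge\gamma r_a+h-2E\ge\gamma r_a.\tag{4.11}$$

By (4.2) we also have $\phi\ge-2t^{0.51}$. The point $z_a+r_av$ is within $O(R)$ of the cone over $F$, on which $g=\rho$. So $\phi(z_a+r_av)\le CR$, and then $\phi(z_a)\le CR$.

Use coordinates in the basis $(v,v')$. The first coordinate of $\pi(s(a))$ is $a$. Since $r_a\ge h/4$, the first coordinates of the segment from $z_a$ to $z_a+r_av$ lie in $J_a=[a-Cr_a,a+Cr_a]$. By the Vitali covering lemma, there are $a_1<\dots<a_k$ in $\mathcal A$ with disjoint intervals $J_{a_j}$ and $\sum_jr_{a_j}\ge c|\mathcal A|$.

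To pass from $z_{a_j}+r_{a_j}v$ to $z_{a_{j+1}}$, we move forward along $v$ and move along $\pm v'$. By (4.5), the second move has length at most $C(s(a_{j+1})-s(a_j)+h)$. Summing (4.11) over $j$, we obtain
$$\gamma\sum_jr_{a_j}\le CR+o(1)(L+kh).$$
Since $kh\le4\sum_jr_{a_j}$ and $R=o(L)$, this proves (4.10). ∎

### 4.3. The strong part of the front

On $\Omega_t$, the set of sites infected by time $s$ is connected for all $s\ge t/2$. Consider the edges that join it to the infinite component of its complement. Their dual edges form a simple cycle. Let $\Gamma_s$ consist of those dual edges whose infected endpoint is strong.

The set $\Gamma_s$ is connected. Otherwise there would be four edges on the cycle, alternately strong and weak. The strong sites form a connected set, and so do the weak sites. We would obtain two disjoint paths inside the cycle with interlacing endpoints, which is impossible.

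**Lemma 4.5.** *Given $M_0$, there is $M_1\ge M_0$ such that the following holds with $M=2M_1$, on $\Omega_t$ and in any boosted process. Let $x$ be flat, with $\|x\|\le4t$, and suppose that $\ell<2h$ on $B(x,Mh)$. If $s\ge t/2$ and $\Gamma_s$ meets $B(x,M_0h)$, then $\Gamma_s\subset B(x,M_1h)$.*

*Proof.* Suppose not. Take a subarc $\Gamma'\subset B(x,M_1h)$ of $\Gamma_s$ that joins $B(x,M_0h)$ to the boundary of $B(x,M_1h)$. Each edge of $\Gamma'$ separates an infected site from an uninfected one. Since $0\le\ell<2h$, we have
$$|T-s|\le3h\quad\text{on }\Gamma'.$$

Let $v$ be as in (4.3), and let $v^\perp$ be a unit vector perpendicular to it. If two points of $\Gamma'$ differ by $av+bv^\perp$, then (4.2) and (4.3) give $\beta|a|\le2|b|+8h$. For large $M_1$, the arc $\Gamma'$ therefore joins the two sides of a strip parallel to $v$ of width at least $cM_1h$. Here $c$ does not depend on $M_1$. Let $p$ be a point of $\Gamma'$ on the middle line of the strip.

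Fix $K$ with $(1-\alpha)(\beta K-9)>2$, and let $z$ be the site nearest to $p+Khv$. Then
$$s+(\beta K-5)h\le T(z)\le s+(2K+5)h.$$
Follow the geodesic realizing $T(z)$ backward, up to the first site $z'$ with $T(z')\le s-6h$. By (4.2), this piece stays within distance $CKh$ of $z$. It is inside the strip if $M_1$ is large.

Add to this piece the ray from $z$ in the direction $v$ and the ray from $z'$ in the direction $-v$. The resulting curve separates the two sides of the strip, so it meets $\Gamma'$.

By (4.3), within $B(x,M_1h)$ we have $T>s+3h$ on the first ray and $T<s-3h$ on the second. So neither ray meets $\Gamma'$, and the geodesic crosses an edge of $\Gamma'$. It then contains a strong site $q$ with $T(q)\le s+4h$. Lemma 4.2(c) gives
$$\ell(z)\ge(1-\alpha)(\beta K-9)h>2h,$$
which is a contradiction. ∎

We now fix $C_0=2/\alpha$ and $M_0=6C_0$. This fixes $M_1$ and $M$.

### 4.4. Boosting the strong type

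Write $w_e=Q(\zeta_e)$, where the $\zeta_e$ are independent standard Gaussian variables and $Q$ is increasing. The set on which $Q'=0$ is mapped by $Q$ to a Lebesgue null set. Since $\mu$ is absolutely continuous, $Q'>0$ almost everywhere. Put
$$\varepsilon=t^{-0.66},\qquad N=t^{1.31}.$$
To *boost* an edge is to replace its weight by $\tilde w_e=Q(\zeta_e-\varepsilon)$.

We define a boosted process, with infection times $\tilde\tau$ and strong boundaries $\tilde\Gamma_s$, by the following rule. Suppose that a site $q$ becomes strong at a time $s\in[t,2t]$. We boost all edges from $q$ to uninfected sites, provided that

1. $\tilde\Gamma_s$ has diameter at most $2M_1h$;
2. $q$ is within distance $2M_1h$ of $\tilde\Gamma_s$;
3. fewer than $N$ edges have been boosted so far.

For an edge that is never boosted, set $\tilde w_e=w_e$.

**Lemma 4.6.** *The total variation distance between the laws of the boosted process and the original process tends to zero as $t\to\infty$.*

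*Proof.* Reveal the Gaussian variable of an edge, after any shift, when its first endpoint is infected. Both processes are the same function of the resulting sequence.

For the original process this sequence is i.i.d. standard Gaussian. For the boosted process, each term is conditionally Gaussian with variance one and mean $0$ or $-\varepsilon$. The mean is determined by the earlier terms, and it is nonzero at most $N+4$ times. By the chain rule, the relative entropy is at most $(N+4)\varepsilon^2/2$, which tends to zero. Pinsker's inequality concludes the proof. ∎

Let $\pi_0,\pi_1,\dots$ be a path along which the strong type spreads from $A_2$ in the original process. Define its *advance* by $\Delta_j=\tau(\pi_j)-\tilde\tau(\pi_j)$.

**Lemma 4.7.** *Almost surely, every $\pi_j$ is strong in the boosted process, and its lead there is at least $\Delta_j$. For $e=\{\pi_j,\pi_{j+1}\}$,*
$$\Delta_{j+1}\ge\Delta_j+\alpha(w_e-\tilde w_e).$$

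*Proof.* We use induction on $j$, starting from $\Delta_0=0$. If $\pi_j$ is strong in the boosted process, then $\tilde\tau(\pi_{j+1})\le\tilde\tau(\pi_j)+\alpha\tilde w_e$. This gives the displayed inequality. By the last claim of Lemma 4.2,
$$\tilde\tau(\pi_{j+1})\le\tau(\pi_{j+1})<T(\pi_{j+1}).$$
So $\pi_{j+1}$ is strong in the boosted process, and its lead is at least $\Delta_{j+1}$. ∎

### 4.5. Proof of Theorem 2.1

Let $\mathcal C$ be the event of coexistence in the original process. Let $\mathcal D$ and $\tilde{\mathcal D}$ be the events that the weak type is finite in the original and in the boosted process. Lemma 4.7 gives $\mathcal D\subset\tilde{\mathcal D}$ almost surely. We will show that

$$\mathbb P(\mathcal C\setminus\tilde{\mathcal D})\to0.\tag{4.12}$$

By Lemma 4.6, it then follows that
$$\mathbb P(\mathcal D)+o(1)=\mathbb P(\tilde{\mathcal D})\ge\mathbb P(\mathcal D)+\mathbb P(\mathcal C)-o(1),$$
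so $\mathbb P(\mathcal C)=0$.

Work on $\Omega_t\cap(\mathcal C\setminus\tilde{\mathcal D})$. The weak type is infinite in both processes. By König's lemma, the original process has an infinite strong infection path $(\pi_j)$. Parametrize it by its original infection times and interpolate linearly, to obtain a curve $\pi(s)$.

For $i<j$ we have $\alpha T(\pi_i,\pi_j)\le\tau(\pi_j)-\tau(\pi_i)$. Together with (4.2), this gives the second bound in (4.5). The first bound follows from (4.2) and Lemma 4.3(b). So Proposition 4.4 applies.

*The advance is small.* There is a flat point $\pi(s)$ with $s\in[2.9t,3t]$. The advance is nondecreasing, so (4.4) and Lemma 4.7 give

$$0\le\Delta_j<2h\qquad\text{whenever }\tau(\pi_j)\le2.8t.\tag{4.13}$$

Later sites of the path have $\tilde\tau>2.5t$, by Lemma 4.3(b) applied to the boosted process.

*The strong boundary follows $\pi$.* Let $s'\in[t,2t]$, and consider the last site $\pi_j$ of the path that is infected by time $s'$ in the boosted process. The rest of the path is infinite and uninfected. So the edge $\{\pi_j,\pi_{j+1}\}$ is dual to an edge of $\tilde\Gamma_{s'}$. By (4.13), $s'-t^{0.01}\le\tau(\pi_j)\le s'+2h$. Hence

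$$\tilde\Gamma_{s'}\text{ meets }B(\pi(s'),3C_0h).\tag{4.14}$$

It follows that every boosted edge is within distance $Ch$ of $\pi([t,2t])$. By (4.5), there are at most $Cth<N$ such edges. So condition 3 of the rule always holds.

*Many edges of $\pi$ are boosted.* By Proposition 4.4, there are at least $ct/h$ times $s\in[1.1t,1.9t]$, at mutual distance at least $h$, for which $\pi(s)$ is flat. Fix one of them, and let $e$ be an edge that $\pi$ traverses during $[s,s+h]$.

In the boosted process, the first endpoint of $e$ to be infected is strong. By (4.13), it is infected at a time $s'\in[s-2h,s+h]$. By (4.5) and (4.14), $\tilde\Gamma_{s'}$ meets $B(\pi(s),M_0h)$. Now (4.4) and Lemma 4.5 give
$$\tilde\Gamma_{s'}\subset B(\pi(s),M_1h).$$
The edge $e$ also lies in this ball. So conditions 1 and 2 hold, and $e$ is boosted.

Since $|\tau(x)-\tau(y)|\le T(x,y)$, (4.2) shows that $\pi$ travels a distance at least $h/3$ during $[s,s+h]$. It therefore traverses at least $ch$ edges. In total, at least $c_2t$ of the edges that $\pi$ traverses before time $2t$ are boosted, for a constant $c_2>0$.

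*The advance is large.* There are at most $C4^n$ self-avoiding paths of $n$ edges that start in $A_2$. We use this twice.

First, choose $\theta$ with $\mathbb Ee^{-\theta w_e}\le1/8$. Markov's inequality gives $C_1$ such that, with probability tending to one, every such path with $n=\lceil C_1t\rceil$ edges has weight more than $2t/\alpha$. Then $\pi$ traverses fewer than $n$ edges before time $2t$.

Second, call an edge *inert* if $Q(\zeta_e)-Q(\zeta_e-\varepsilon)<\delta\varepsilon$. Edges are inert independently, with some probability $p$. Since $Q'>0$ almost everywhere, a suitable fixed $\delta>0$ makes $p$ as small as we wish for all large $t$. The probability that one of our paths of $n$ edges contains $c_2t/2$ inert edges is at most $C8^np^{c_2t/2}$. This tends to zero if $p$ is small enough.

Outside these two events of vanishing probability, $\pi$ traverses at least $c_2t/2$ boosted edges that are not inert before time $2t$. By Lemma 4.7, its advance at that time is at least
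$$\tfrac12\alpha\delta c_2\,\varepsilon t=c\,t^{0.34}>2h.$$
This contradicts (4.13). So (4.12) holds, and the theorem is proved. ∎

## 5. Proof of Theorem 3.1

Under (3.1) the errors at different scales are summable. We can then prove flatness down to a bounded scale, and no boosting is needed.

Call a site $x$ *$K$-regular* if, for every dyadic $r\ge K$,
$$\big|T(y,y')-\|y-y'\|\big|\le r^{0.6}\qquad\text{for all sites }y,y'\in B(x,r).$$
By (4.1), a given site is $K$-regular with probability at least $3/4$ when $K$ is large.

**Lemma 5.1.** *For large $K$, almost surely every infinite strong infection path contains infinitely many $K$-regular sites.*

*Proof.* For each dyadic $r$, tile space by cubes of side $r$. Surround each cube by a concentric ball of radius $Cr$, with $C$ large. Call the cube *bad* if, for some site $x$ in it, one of the following occurs:

- the estimate above fails at scale $r$ for passage times computed inside the ball;
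- the passage time from $B(x,r)$ to the boundary of the ball is less than $3r$.

Sites of cubes that are not bad satisfy the estimate at scale $r$ for the true passage times. Badness has a bounded range of dependence. By (4.1), it has probability at most $e^{-r^{0.08}}$ for large $r$.

Stop a strong infection path when it first leaves $B(0,n)$. For large $n$, its weight is at most $2n/\alpha$, because $\tau\le T$. By the path count of Section 4.5, it has at most $Cn$ edges. So for $K\le r\le n^{1/2}$, it meets a connected set of at most $Cn/r$ cubes.

There are at most $C^{n/r}$ such sets. The probability that one of them contains more than $r^{-0.04}n/r$ bad cubes is at most
$$C^{n/r}\exp(-cr^{0.04}n/r)\le e^{-n^{1/2}},$$
if $K$ is large. Also, almost surely for large $n$, no bad cube with $r>n^{1/2}$ meets $B(0,2n)$.

By the Borel–Cantelli lemma, for large $n$ the irregular sites of the stopped path are covered by cubes of total side length at most $CK^{-0.04}n$. For large $K$, these cannot cover a crossing of $B(0,n)\setminus B(0,n/2)$. ∎

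Fix such a $K$. Constants may now depend on it.

**Lemma 5.2.** *There is $\theta>0$ such that, if $x$ is $K$-regular, $\|x\|$ is large and $v=x/\|x\|$, then*
$$T(x+rv)\ge T(x)+r-C(1+r)^{1-\theta}\qquad\text{for all } r\ge0.$$

*Proof.* Let $f(r)=T(x+rv)-T(x)$. For bounded $r$ the claim is immediate from regularity. If $r^{3/2}\ge\|x\|/4$, regularity gives
$$f(r)\ge r-C(\|x\|+r)^{0.6}\ge r-Cr^{0.9}.$$

For the remaining $r$, take a site $y$ on the geodesic realizing $T(x+rv)$, at distance $r^{3/2}+O(1)$ from $x+rv$. Bound $T(x)$ and $T(x+2rv)$ from above by paths through $y$. Regularity and (3.1) give
$$f(2r)-2f(r)\le Cr^{0.9}+Cr^{\kappa}r^{3(1-\kappa)/2}\le Cr^{1-\theta},\qquad \theta=\min\Big(0.1,\frac{\kappa-1}2\Big).$$
Thus $f(r)/r\ge f(2r)/(2r)-Cr^{-\theta}$. Iterate this up to the range already treated. The errors form a geometric series. ∎

*Proof of Theorem 3.1.* Let $m$ be a large constant, and let $m'$ be a larger constant depending on $m$. Write $W$ for the current set of weak sites. Say that a configuration has an *opening* if there are a site $x$ and a unit vector $v$ such that:

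- $x$ is joined to a strong site by a path $P$ of at most $m'$ sites, none of them weak;
- $\operatorname{dist}(x+rv,W)\ge\beta r+m/2$ for all $r\ge0$.

*Openings occur infinitely often if the strong type is infinite.* Let $x$ be a distant $K$-regular site on an infinite strong infection path. Let $q$ be the last earlier site of the path with $\tau(q)\le\tau(x)-m$. The sites between $q$ and $x$ are within passage time $m/\alpha$ of $x$. By regularity there are at most $Cm^d$ of them, which gives $P$.

At time $\tau(q)$, every $y\in W$ has $T(y)=\tau(y)\le T(x)-m$. By Lemma 5.2,
$$T(y,x+rv)\ge T(x+rv)-T(y)\ge r+m-C(1+r)^{1-\theta}.$$
By regularity, $\|x+rv-y\|\ge\beta r+m/2$ when $m$ is large. So there is an opening at time $\tau(q)$.

*An opening leads to the extinction of the weak type with probability bounded below.* By the memoryless property, the future is driven by fresh i.i.d. exponential weights $w'$. With probability at least $1/2$, the site $x$ is $K$-regular for $w'$ and all edges touching $P$ have $w'$-weight at least $\delta$. Here $\delta\in(0,1)$ depends only on $m'$ and $d$.

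Take such a $w'$, and replace the weights on $P$ by independent exponential variables conditioned to have sum less than $\delta$. This change has a density bounded in terms of $m'$ and $\delta$. It therefore suffices to prove extinction for the changed weights. With these weights, the strong type occupies $P$ before time $\delta$, and the weak type never uses an edge of $P$.

Choose $\eta>0$ with $\alpha(1+3\eta)<\beta-4\eta$. Let $r_0=0$, $r_1=K$ and $r_{j+1}=(1+\eta)r_j$. Join the successive points $x+r_jv$ by $w'$-geodesics. By regularity, a site on the piece starting at $x+r_jv$ is within distance $3\eta r_j+C$ of that point. It is reached from $x$ with weight at most $(1+3\eta)r_j+C$. These constants do not depend on $m$.

For large $m$, the $w'$-passage time from $W$ to the same site is at least $(\beta-4\eta)r_j+m/3$. By induction along the route, the strong type reaches each of its sites before the weak type can. It travels at asymptotic speed larger than one, so its lead grows linearly. By Lemma 4.3(b), the weak type is almost surely finite.

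Let $\mathcal F_n$ be the history up to the $n$th infection, and let $\mathcal D$ be the event that the weak type is finite. We have shown that, on the event that the strong type is infinite, $\mathbb P(\mathcal D\mid\mathcal F_n)\ge c$ for infinitely many $n$. By Lévy's zero–one law, $\mathcal D$ occurs almost surely on this event. ∎
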